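\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\uk}{\underline{k}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\hI}{\widehat{\mathcal{I}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Qp}{\mathbb{Q}_{p}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\nr}{nr}

\begin{document}
\title[Invariant Norms in Arbitrary Weight]{Invariant Norms on Unramified Principal Series of $GL_{2}(F)$ in Arbitrary Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Breuil and Schneider \cite{BS} predicts which locally
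algebraic representations of $GL_{n}(F)$, for $F$ a finite extension of
$\Qp$, carry an invariant norm. For unramified principal series of
$GL_{2}(F)$, it says that a natural lattice in the cokernel of an operator
$T-a$ is separated. In \cite{Bre,DI} Breuil and de Ieso proved this for
small weights, and in \cite{Ass} Assaf reached larger weights by a long
computation, under conditions on the weight and on the valuation of $a$.
We give a short proof of Assaf's theorem, based on the symmetry of the Hecke
operator $T$. The proof uses none of these conditions, so it applies to
every weight and every integral $a$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction, Notation and Main Results}

\subsection{Introduction}

Let $F$ be a finite extension of $\Qp$. The $p$-adic local Langlands
programme seeks to match $n$-dimensional $p$-adic representations of
$Gal(\overline{F}/F)$ with unitary Banach representations of $GL_{n}(F)$.
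To a de Rham representation with distinct Hodge-Tate weights, Breuil and
Schneider \cite{BS} attach a product $\rho\otimes\pi$ of an algebraic and a
smooth representation of $GL_{n}(F)$. Extending a conjecture of Schneider
and Teitelbaum \cite{ST}, they predict that such a product has an invariant
norm exactly when it comes from a Galois representation.

For $GL_{2}(\Qp)$, the crystalline case is known by the work of Berger and
Breuil \cite{BB}, which uses $(\varphi,\Gamma)$-modules, and of
Pa\v{s}k\={u}nas \cite{Pas}. For general $F$, the necessity of the condition
is due to Hu \cite{Hu}, building on Emerton \cite{Eme}, and Sorensen
\cite{Sor} settled the discrete series. The patching method of \cite{CEG}
produces norms when suitable automorphy lifting theorems are available. For
non-ordinary principal series of $GL_{2}(F)$, the direct local methods of
Breuil \cite{Bre}, Vign\'eras \cite{Vig}, de Ieso \cite{DI}, Assaf, Kazhdan
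and de Shalit \cite{AKS}, Assaf \cite{Ass}, and Ghate and Pandey \cite{GP}
all require a bound on the weights.

Here we treat $n=2$ and $\pi$ an unramified principal series. Then
$\rho\otimes\pi$ is the cokernel of an operator $T-a$ on a normed space of
functions on the Bruhat-Tits tree. When this cokernel is irreducible, it
suffices to show that the image of $T-a$ is not dense. In
\cite{Bre,DI,Ass,GP} the image is controlled by estimating coefficients of
polynomials, one sphere of the tree at a time. We pass instead to the
completion, and argue in three steps.
\begin{enumerate}
\item If $T-a$ has dense image, then it is surjective, because finitely
many vectors generate the space under the group.
\item If it is surjective, then it is injective, because it is symmetric.
\item It is not bijective, because its inverse would be given by a
scalar function on the tree which violates the maximum principle.
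\end{enumerate}

Several ingredients are borrowed. The setting, and the final deduction in
Section \ref{sec:general}, are Breuil's \cite{Bre}. The completion was
studied by Schneider and Teitelbaum \cite{ST}, and step (3) is in substance
their description of the completed Hecke algebra, in which $T-a$ is not a
unit. We prove it directly. Steps (1) and (2) parallel an argument of
Deninger and Schmidt for convolution operators on $\ell^{1}$ of a discrete
group \cite[Theorem 3.2]{DS}, where Kaplansky's theorem on one-sided
inverses plays the role of symmetry. The passage to a single edge in Section
\ref{sec:general} is in the spirit of \cite{Vig}. What is new, to our
knowledge, is the use of steps (1) and (2) in this problem, and the
resulting removal of all conditions on the weights.

\subsection{Notation}

We mostly keep the notation of \cite{Ass}. The field $F$ has ring of
integers $\cO_{F}$, uniformizer $\varpi$, residue field of size $q$, and
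ramification index $e$. The coefficient field $C$ is a finite extension of
$F$, with ring of integers $\cO_{C}$. We assume that the set $S$ of
$\Qp$-embeddings $F\hookrightarrow C$ has $[F:\Qp]$ elements, and that each
$\sigma(\varpi)$, $\sigma\in S$, has a chosen square root in $C$. The
valuation $v_{F}$ on $C$ satisfies $v_{F}(\varpi)=1$, and
$|x|=q^{-v_{F}(x)}$. All norms and seminorms are ultrametric.

Put $G=GL_{2}(F)$, $K=GL_{2}(\cO_{F})$ and
$\alpha=\left(\begin{smallmatrix}1&0\\0&\varpi\end{smallmatrix}\right)$.
Write $Z$ for the center of $G$, $B$ for its upper triangular subgroup, and
$\nr(\lambda)$ for the character $x\mapsto\lambda^{v_{F}(x)}$ of
$F^{\times}$.

Fix $\uk=(k_{\sigma})\in\mathbb{Z}_{\ge0}^{S}$, and set
\[
\tau=\prod_{\sigma\in S}\sigma(\varpi)^{k_{\sigma}/2}.
\]
Thus $|\tau|\le1$, with equality only for $\uk=0$. Let $V$ be the space of
polynomials over $C$ in variables $(x_{\sigma},y_{\sigma})_{\sigma\in S}$
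which are homogeneous of degree $k_{\sigma}$ in each pair
$(x_{\sigma},y_{\sigma})$. The substitutions
$(x_{\sigma},y_{\sigma})\mapsto(x_{\sigma},y_{\sigma})\sigma(g)$ define an
algebraic representation $\rho_{\uk}$ of $G$ on $V$. We always let $G$ act
on $V$ through the twist
\[
gv=\tau^{-v_{F}(\det g)}\rho_{\uk}(g)v,
\]
which is called $\underline{\rho}_{\uk}$ in \cite{Ass}. Let $(e_{i})$ be the
basis of monomials, $V^{0}$ its $\cO_{C}$-span, and $\|v\|$ the largest
absolute value of a coefficient of $v$. The group $KZ$ preserves $V^{0}$ and
$\|\cdot\|$, since $\varpi\in Z$ acts trivially.

Consider the compact inductions
\[
\cI=\ind_{KZ}^{G}V=C[G]\otimes_{C[KZ]}V,\qquad
\cI^{0}=\ind_{KZ}^{G}V^{0}\subset\cI,
\]
and write $[g,v]$ for $g\otimes v$. Let $U\in\End_{C}(V)$ be the
substitution
$(x_{\sigma},y_{\sigma})\mapsto(\sigma(\varpi)x_{\sigma},y_{\sigma})$, and
put $\psi(\kappa_{1}\alpha^{-1}\kappa_{2})=\kappa_{1}U\kappa_{2}$ for
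$\kappa_{1},\kappa_{2}\in KZ$. The Hecke operator is the $G$-endomorphism
of $\cI$ given by
\begin{equation}\label{eq:defT}
T[g,v]=\sum_{x\in KZ\alpha KZ/KZ}[gx,\psi(x^{-1})v].
\end{equation}
Finally, $\cT=G/KZ$ is the set of vertices of the Bruhat-Tits tree, and
$s_{0}$ is the trivial coset. We let $B_{N}\subset\cI$ be the
finite-dimensional space spanned by the $[g,v]$ with
$\dist(s_{0},gs_{0})\le N$.

\subsection{Main Results}

Let $\lambda_{1},\lambda_{2}\in C^{\times}$ satisfy
$\lambda_{1}/\lambda_{2}\notin\{1,q^{2}\}$, so that the unnormalized smooth
induction
$\pi=\Ind_{B}^{G}(\nr(\lambda_{1}^{-1})\otimes\nr(\lambda_{2}^{-1}))$ is
irreducible. The prediction of Breuil and Schneider takes the following form
(see \cite{DI} or \cite[Conjecture 1.1]{Ass}).

\begin{conjecture}\label{conj}
There is a $G$-invariant norm on $\rho_{\uk}\otimes\pi$ if and only if
\[
|\lambda_{1}\lambda_{2}|=|\tau|^{2},\qquad|\lambda_{1}|\le1,\qquad
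|q\lambda_{2}|\le1.
\]
\end{conjecture}

For $a\in\cO_{C}$, put
\[
\Pi_{\uk,a}=\cI/(T-a)\cI,\qquad
\Theta_{\uk,a}=\mathrm{Im}\left(\cI^{0}\rightarrow\Pi_{\uk,a}\right).
\]
The lattice $\Theta_{\uk,a}$ is \emph{separated} if it contains no
$C$-line, and in that case its gauge is a $G$-invariant norm on
$\Pi_{\uk,a}$. The link with the conjecture is the following standard fact
\cite{Bre,DI}. If $a\ne\pm(q+1)\tau$, then $\Pi_{\uk,a}$ is irreducible.
For $\pi$ as above with $\lambda_{1}\lambda_{2}=\tau^{2}$, the number
$a=\lambda_{1}+q\lambda_{2}$ differs from $\pm(q+1)\tau$, and
\begin{equation}\label{eq:ps}
\Pi_{\uk,a}\simeq\rho_{\uk}\otimes\pi.
\end{equation}

The main theorem of \cite{Ass} is the following.

\begin{thm}[{\cite[Theorem 1.3]{Ass}}]\label{thm:assaf}
Suppose that $\uk$ has a single nonzero entry $k=dq+r$, where $0\le r<q$.
Then $\Theta_{\uk,a}$ is separated in each of these cases:

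$(i)$ $k\le q^{2}/2$, $r<q-d$ and $0\le v_{F}(a)\le1$;

$(ii)$ $k\le q^{2}/2$, $2v_{F}(a)-1\le r<q-d$ and $1\le v_{F}(a)\le e$;

$(iii)$ $k\le\min(pq-1,q^{2}/2)$, $r\ge d-1$ and $v_{F}(a)\ge d$.
\end{thm}

There it is stated for irreducible $\pi$. It is deduced from
\cite[Theorem 4.4]{Ass}, which does not assume irreducibility and asserts,
in the same three cases, the implication \eqref{eq:estimate} below for large
$N$, with $\epsilon$ allowed to depend on $N$. Our result contains both
statements.

\begin{thm}\label{thm:main}
Let $\uk\in\mathbb{Z}_{\ge0}^{S}$ and $a\in\cO_{C}$ be arbitrary. Then
$\Theta_{\uk,a}$ is separated. Moreover, there is an integer $\epsilon\ge0$
such that, for all $N\ge1$, $n\in\mathbb{Z}$ and $f\in\cI$,
\begin{equation}\label{eq:estimate}
(T-a)f\in B_{N}+\varpi^{n}\cI^{0}\quad\Longrightarrow\quad
f\in B_{N-1}+\varpi^{n-\epsilon}\cI^{0}.
\end{equation}
\end{thm}

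\begin{cor}
Conjecture \ref{conj} holds for every $F$ and every $\uk$.
\end{cor}

\begin{proof}
The conditions are necessary by \cite{Eme,Hu}. Suppose that they hold.
After enlarging $C$ and twisting by an unramified character with values in
$\cO_{C}^{\times}$, we may assume that $\lambda_{1}\lambda_{2}=\tau^{2}$.
Since $\lambda_{1}+q\lambda_{2}\in\cO_{C}$, Theorem \ref{thm:main} and
\eqref{eq:ps} provide the norm.
\end{proof}

\section{Preliminaries}

\subsection{Functions on the Bruhat-Tits Tree}

The tree is $(q+1)$-regular, stabilizers of vertices are open, and $G$ is
transitive on ordered pairs of vertices at any given distance \cite{Ser}. We
write $s\sim t$ for adjacent vertices. Each vertex $s=gs_{0}$ defines a norm
$\|v\|_{s}=\|g^{-1}v\|$ on $V$, and $\|gv\|_{gs}=\|v\|_{s}$ for all $g\in G$
and $s\in\cT$.

Let $\delta_{s}\otimes v$ be the function $\cT\rightarrow V$ with value $v$
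at $s$ and $0$ elsewhere. The map $[g,v]\mapsto\delta_{gs_{0}}\otimes gv$
identifies $\cI$ with the space of finitely supported functions
$f:\cT\rightarrow V$, with the action $(gf)(s)=g\left(f(g^{-1}s)\right)$.
The lattice $\cI^{0}$ becomes the unit ball of the $G$-invariant norm
\[
\|f\|=\max_{s\in\cT}\|f(s)\|_{s}.
\]
The completion $\hI$ of $\cI$ consists of the functions for which
$\|f(s)\|_{s}\rightarrow0$ as $s\rightarrow\infty$.

On $V$ we have
\begin{equation}\label{eq:U}
U=\rho_{\uk}(\varpi\alpha^{-1})=\tau^{2}\rho_{\uk}(\alpha^{-1})
=\tau\alpha^{-1}.
\end{equation}
Hence $\psi(x^{-1})v=\tau x^{-1}v$ in \eqref{eq:defT}, and $T$ is $\tau$
times the adjacency operator:
\begin{equation}\label{eq:T}
(Tf)(s)=\tau\sum_{t\sim s}f(t).
\end{equation}

\begin{rem}
Our $T$ is the operator defined by \cite[Lemma 3.1]{Ass} and used in the
computations there. The factor $\tau$ of \eqref{eq:U} is missing from the
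comment which follows that lemma.
\end{rem}

\subsection{The Algebraic Representation}

We need three elementary properties of $V$.

\begin{lem}\label{lem:V}
$(i)$ For all $s,t\in\cT$ we have
$\max_{v\ne0}\|v\|_{t}/\|v\|_{s}=|\tau|^{-\dist(s,t)}$.

$(ii)$ The image of any open subgroup of $G$ spans $\End_{C}(V)$.

$(iii)$ There is a nondegenerate bilinear form on $V$ such that
$|\langle v,w\rangle|\le\|v\|_{s}\|w\|_{s}$ for all $v,w\in V$ and all
$s\in\cT$.
\end{lem}

\begin{proof}
$(i)$ We may take $s=s_{0}$ and $t=\alpha^{n}s_{0}$ with $n\ge0$. Then
$\|v\|_{t}=|\tau|^{-n}\|U^{n}v\|$ by \eqref{eq:U}. The operator $U^{n}$ has
norm $1$, as it preserves $V^{0}$ and fixes
$\prod_{\sigma}y_{\sigma}^{k_{\sigma}}$.

$(ii)$ The span is a closed subalgebra, so by differentiation it contains
the image of
$\mathfrak{sl}_{2}(F)\otimes_{\Qp}C=\prod_{\sigma}\mathfrak{sl}_{2}(C)$.
This Lie algebra acts absolutely irreducibly on
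$V=\bigotimes_{\sigma}\mathrm{Sym}^{k_{\sigma}}C^{2}$, and Burnside's
theorem applies.

$(iii)$ Take the classical apolar pairing
$\langle P,Q\rangle=P\left((\partial/\partial y_{\sigma},-\partial/\partial x_{\sigma})_{\sigma}\right)Q$.
Its matrix in the basis of monomials has exactly one nonzero entry in each
row and column, and that entry is an integer. This gives nondegeneracy, and
the inequality at $s_{0}$. For linear forms $\ell_{\sigma},m_{\sigma}$ in
$x_{\sigma},y_{\sigma}$ we have
\[
\Bigl\langle\prod_{\sigma}\ell_{\sigma}^{k_{\sigma}},
\prod_{\sigma}m_{\sigma}^{k_{\sigma}}\Bigr\rangle
=\prod_{\sigma}k_{\sigma}!\,\det(\ell_{\sigma},m_{\sigma})^{k_{\sigma}},
\]
and such products span $V$. Thus $g\in G$ multiplies the form by
$\tau^{-2v_{F}(\det g)}\prod_{\sigma}\sigma(\det g)^{k_{\sigma}}$. This is a
unit, so the inequality holds at $gs_{0}$ as well.
\end{proof}

By $(i)$ and \eqref{eq:T} we have $\|Tf\|\le\|f\|$. So $T$ extends to a
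continuous $G$-endomorphism of $\hI$, still given by \eqref{eq:T}.

\section{Proof of Separability}

\subsection{The main step}

Fix $a\in\cO_{C}$, and let $\mathcal{J}$ be the closure of $(T-a)\cI$ in
$\cI$. The union of $0$ and the $C$-lines contained in $\Theta_{\uk,a}$ is
\begin{equation}\label{eq:lines}
\bigcap_{n\ge0}\varpi^{n}\Theta_{\uk,a}=\mathcal{J}/(T-a)\cI.
\end{equation}
We must show that this subrepresentation of $\Pi_{\uk,a}$ vanishes. The main
step is that it is a proper one.

\begin{prop}\label{prop:notdense}
The subspace $(T-a)\cI$ is not dense in $\cI$.
\end{prop}

The proposition is the combination of the next three lemmata.

\begin{lem}
If $(T-a)\cI$ is dense in $\cI$, then $T-a$ is surjective on $\hI$.
\end{lem}

\begin{proof}
For each of the finitely many monomials $e_{i}$, choose $f_{i}\in\cI$ with
\[
\left\Vert [1,e_{i}]-(T-a)f_{i}\right\Vert \le\tfrac{1}{2}.
\]
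For each $s\in\cT$, choose $g_{s}\in G$ with $g_{s}s_{0}=s$. Every
$f\in\hI$ is uniquely a sum $\sum_{s,i}c_{s,i}\,g_{s}[1,e_{i}]$ with
$c_{s,i}\rightarrow0$, and $\|f\|=\max|c_{s,i}|$. Since
$\|g_{s}f_{i}\|=\|f_{i}\|$, the formula $Rf=\sum_{s,i}c_{s,i}\,g_{s}f_{i}$
defines a bounded operator on $\hI$. As $T$ commutes with $G$,
\[
f-(T-a)Rf=\sum_{s,i}c_{s,i}\,g_{s}\bigl([1,e_{i}]-(T-a)f_{i}\bigr),
\]
which has norm at most $\frac{1}{2}\|f\|$. Hence $(T-a)R$ is invertible, by
the geometric series, and $T-a$ is surjective.
\end{proof}

\begin{lem}
If $T-a$ is surjective on $\hI$, then it is injective on $\hI$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:V}$(iii)$, the sum
$(f,h)=\sum_{s}\langle f(s),h(s)\rangle$ converges and defines a continuous
bilinear form on $\hI$. By \eqref{eq:T},
\[
(Tf,h)=\tau\sum_{(s,t):\,s\sim t}\langle f(t),h(s)\rangle=(f,Th)
\]
for $f,h\in\cI$, and so $(Tf,h)=(f,Th)$ on $\hI$ by continuity. If
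$(T-a)h=0$, then $(f,h)=0$ for every $f\in(T-a)\hI=\hI$. Taking
$f=\delta_{s}\otimes v$ gives $\langle v,h(s)\rangle=0$ for all $s$ and $v$,
so $h=0$.
\end{proof}

\begin{lem}
The operator $T-a$ is not bijective on $\hI$.
\end{lem}

\begin{proof}
Suppose that it is, and put $f_{v}=(T-a)^{-1}(\delta_{s_{0}}\otimes v)$ for
$v\in V$. The inverse commutes with $G$, so $f_{gv}=gf_{v}$ for $g\in K$.
Therefore, for each vertex $s$, the endomorphism $v\mapsto f_{v}(s)$ of $V$
commutes with the stabilizer of $s$ in $K$. By Lemma \ref{lem:V}$(ii)$ it
is a scalar:
\[
f_{v}(s)=\phi(s)v,\qquad\phi(s)\in C.
\]
By Lemma \ref{lem:V}$(i)$,
\[
m(s):=|\phi(s)|\,|\tau|^{-\dist(s_{0},s)}=\max_{i}\|f_{e_{i}}(s)\|_{s}.
\]
Thus $m$ is not identically zero, and it tends to $0$ at infinity. Among
the finitely many vertices where $m$ is maximal, choose $s$ farthest from
$s_{0}$. Let $t$ be a neighbour of $s$ which is farther from $s_{0}$. As
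$t\ne s_{0}$, the function $(T-a)f_{v}$ vanishes at $t$, that is,
\[
\tau\phi(s)=a\phi(t)-\tau\sum_{u\sim t,\ u\ne s}\phi(u).
\]
The choice of $s$ gives $m(t)<m(s)$ and $m(u)<m(s)$, which mean
$|\phi(t)|<|\tau\phi(s)|$ and $|\phi(u)|<|\tau^{2}\phi(s)|$. Since
$|a|\le1$ and $|\tau|\le1$, every term on the right has smaller absolute
value than the left side. This is a contradiction.
\end{proof}

\subsection{The case $a\ne\pm(q+1)\tau$}

Here $\Pi_{\uk,a}$ is irreducible. By Proposition \ref{prop:notdense} the
subrepresentation \eqref{eq:lines} is proper, so it is zero, and
$\Theta_{\uk,a}$ is separated. This proves Theorem \ref{thm:assaf} under its
original hypothesis that $\pi$ is irreducible, and it is all that Conjecture
\ref{conj} requires.

\subsection{The general case}\label{sec:general}

It remains to include the two exceptional values of $a$, and to prove
\eqref{eq:estimate}. The following argument treats all $a\in\cO_{C}$ at
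once, and does not use the irreducibility of $\Pi_{\uk,a}$.

For $h\in\cI$, let $\nu(h)$ be the distance from $h$ to $(T-a)\cI$. This is
a $G$-invariant seminorm on $\cI$, and it is nonzero by Proposition
\ref{prop:notdense}.

\begin{lem}\label{lem:edge}
If $\uk\ne0$, there is a constant $c_{0}$ such that $\|h\|\le c_{0}\nu(h)$
for every $h\in\cI$ supported on two adjacent vertices.
\end{lem}

\begin{proof}
All edges are conjugate under $G$, and all norms on a finite-dimensional
space are equivalent. So it suffices to fix $s\sim t$ and show that $\nu$ is
a norm on the functions supported on $\{s,t\}$.

Suppose that $\nu(\delta_{s}\otimes v_{1}+\delta_{t}\otimes v_{2})=0$ with,
say, $v_{1}\ne0$. Lemma \ref{lem:V}$(ii)$, applied to the subgroup fixing
$s$ and $t$, gives $\nu(\delta_{s}\otimes Av_{1}+\delta_{t}\otimes Av_{2})=0$
for all $A\in\End_{C}(V)$. Choose a linear form $\ell$ on $V$ with
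$\ell(v_{1})=1$, put $b=\ell(v_{2})$, and take $A=\ell(\cdot)v$. We obtain
\[
\nu(\delta_{s}\otimes v)=|b|\,\nu(\delta_{t}\otimes v)\qquad
\text{for all }v\in V.
\]
By $G$-invariance this holds for every ordered pair of adjacent vertices.
Subtracting the equations for $(s,t)$ and $(t,s)$ shows that
$\nu(\delta_{s}\otimes v)=\nu(\delta_{t}\otimes v)$. Hence
$v\mapsto\nu(\delta_{s}\otimes v)$ does not depend on $s$, and is a
$G$-invariant seminorm on $V$. It is nonzero because $\nu$ is, so it is a
norm because $V$ is irreducible. But by \eqref{eq:U}, $\alpha$ multiplies
$\prod_{\sigma}y_{\sigma}^{k_{\sigma}}$ by $\tau$, and $|\tau|<1$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s\sim t$, let $X$ be the set of vertices closer to $t$ than to $s$, and
let $\mathbf{1}_{X}$ be its characteristic function. We claim that
\begin{equation}\label{eq:half}
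\|f(s)\|_{s}\le c\,\|\mathbf{1}_{X}\cdot(T-a)f\|\qquad\text{for all }f\in\cI,
\end{equation}
with a constant $c$ independent of $s$, $t$ and $f$.

Suppose first that $\uk\ne0$. As $\{s,t\}$ is the only edge leaving $X$,
formula \eqref{eq:T} gives
\[
h:=(T-a)(\mathbf{1}_{X}f)-\mathbf{1}_{X}\cdot(T-a)f
=\tau\bigl(\delta_{s}\otimes f(t)-\delta_{t}\otimes f(s)\bigr).
\]
By Lemma \ref{lem:V}$(i)$ and Lemma \ref{lem:edge},
\[
|\tau|^{2}\|f(s)\|_{s}\le|\tau|\,\|f(s)\|_{t}\le\|h\|\le c_{0}\nu(h)
\le c_{0}\|\mathbf{1}_{X}\cdot(T-a)f\|,
\]
which is \eqref{eq:half}. If $\uk=0$, then $V=C$ and $\tau=1$, and we may
assume that $f(s)\ne0$. Among the vertices where $|f|$ attains its maximum
on $X\cup\{s\}$, choose $s'$ farthest from $s$. Let $t'\in X$ be a neighbour
of $s'$ which is farther from $s$. Then
$|((T-a)f)(t')|=|f(s')|\ge|f(s)|$, so \eqref{eq:half} holds with $c=1$.

Choose an integer $\epsilon\ge0$ with $q^{\epsilon}\ge c$, and suppose that
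$(T-a)f\in B_{N}+\varpi^{n}\cI^{0}$. Given $s$ with $\dist(s_{0},s)\ge N$,
take for $t$ a neighbour of $s$ farther from $s_{0}$. Then $X$ lies outside
the ball of radius $N$, and \eqref{eq:half} yields
$\|f(s)\|_{s}\le|\varpi|^{n-\epsilon}$. This proves \eqref{eq:estimate}.

Finally, let $h\in\mathcal{J}$, and choose $N\ge1$ with $h\in B_{N}$. For
each $n$ there is $f\in\cI$ with $h\in(T-a)f+\varpi^{n}\cI^{0}$. By
\eqref{eq:estimate},
\[
h\in(T-a)B_{N-1}+\varpi^{n-\epsilon}\cI^{0}\qquad\text{for all }n.
\]
The space $(T-a)B_{N-1}$ is finite-dimensional, hence closed, so it contains
$h$. Thus $\mathcal{J}=(T-a)\cI$, and $\Theta_{\uk,a}$ is separated by
\eqref{eq:lines}.
\end{proof}

\begin{rem}
The deduction of \eqref{eq:estimate} from \eqref{eq:half} works equally for
balls centered on an edge, which also occur in \cite{Ass}. Our argument
shows that $\epsilon$ exists, as \cite[Theorem 4.4]{Ass} asserts, but does
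not compute it. The calculations of \cite{Ass} give explicit values in the
range which they cover.
\end{rem}

\end{document}
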